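\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\sl}{\operatorname{sl}}

\begin{document}

\title[Elliptic Functions at Logarithms]{Algebraic Independence of Values of
Elliptic Functions at Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 11J89, 11J85; Secondary: 33E05, 11G15}
\keywords{Algebraic independence, complex multiplication, Weierstrass
functions, theta series, logarithms of algebraic numbers.}

\begin{abstract}
It has been known since 1983 that an elliptic function with complex
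multiplication and algebraic invariants takes algebraically independent values
at suitably independent algebraic points. The elliptic forms of Schanuel's
conjecture predict the same for logarithms of algebraic numbers, once the
function is scaled to have period $2\pi i$. We prove this prediction, and show
that the scale factor is independent of the values as well. For instance, the
sums $\sum_{n\in\Z}\operatorname{sech}(\pi n+\log p)$, with $p$ running through
$1$ and the primes, are algebraically independent.
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

Our subject is the arithmetic of the numbers
\begin{equation}
   \wp(\log\alpha)=\frac1{12}+\sum_{n\in\Z}\frac{q^n\alpha}{(1-q^n\alpha)^2}
   -2\sum_{n=1}^\infty\frac{q^n}{(1-q^n)^2},\qquad q:=e^{2\pi i\tau},
   \label{wpdef}
\end{equation}
where $\alpha$ is a nonzero algebraic number and $\Im\tau>0$. Here $\wp$ is the
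Weierstrass function with periods $2\pi i$ and $2\pi i\tau$, so the choice of
logarithm is immaterial. Its invariants are $g_2=E_4(\tau)/12$ and
$g_3=-E_6(\tau)/216$. When $\tau$ is imaginary quadratic, $\wp$ has complex
multiplication, and we shall prove the following.

\begin{theorem}
\label{T1}
Let $\tau$ be imaginary quadratic, and let $g$ be a nonzero member of
$\{g_2,g_3\}$. If $\alpha_1,\dots,\alpha_k$ are multiplicatively independent
algebraic numbers, then
\[
   g,\ \wp(\log\alpha_1),\ \dots,\ \wp(\log\alpha_k)
\]
are finite and algebraically independent over $\Q$.
\end{theorem}

When $\alpha$ is a root of unity,~(\ref{wpdef}) is the value of a modular form,
and is covered by the theorems of Chudnovsky~\cite{Chud} and
Nesterenko~\cite{Nest}. For other $\alpha$, a single transcendence statement can
be extracted from the theory of periods of the third
kind~\cite{Laur,Wald,Wust2}. Fields of large transcendence degree generated by
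elliptic values have been obtained when the arguments form an array of
products~\cite{MW,Phil2}. The closest relative of Theorem~\ref{T1} is the
elliptic Lindemann--Weierstrass theorem of Philippon~\cite{Phil1} and
W\"ustholz~\cite{Wust1}, in which the invariants and the arguments are
algebraic; see~\cite{Bert2} for a recent extension. We know of no earlier result
that gives arbitrarily many independent numbers of the form~(\ref{wpdef}).

Theorem~\ref{T1} is predicted by Bertolin's elliptico-toric
conjecture~\cite{Bert1}, that is, by the split semi-elliptic conjecture of
Bertolin and Waldschmidt~\cite{BW}. For the data at hand, that conjecture
asserts the algebraic independence of the $3k+2$ numbers
\begin{equation}
   \pi,\quad g,\quad \log\alpha_j,\quad \wp(\log\alpha_j),\quad
   \zeta(\log\alpha_j)\qquad(1\le j\le k),
   \label{conj}
\end{equation}
where $\zeta$ is the Weierstrass zeta function. We settle the part concerning
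$g$ and $\wp$. The remaining numbers in~(\ref{conj}) do not enter our argument.

Two special cases can be stated without the Weierstrass function. First, the
numbers
\[
   \sum_{n\in\Z}\frac1{p\,e^{\pi n}+p^{-1}e^{-\pi n}},
   \qquad p=1,2,3,5,7,11,\dots,
\]
are algebraically independent. The first of them is the classical
$\Gamma(\frac14)^2/(4\pi^{3/2})$. Second, if $\sl$ is the lemniscate sine and
$\varpi=2\int_0^1(1-x^4)^{-1/2}dx$, then so are
\[
   \frac\varpi\pi,\quad \sl\Big(\frac{\varpi\log2}{\pi}\Big),\quad
   \sl\Big(\frac{\varpi\log3}{\pi}\Big),\quad
   \sl\Big(\frac{\varpi\log5}{\pi}\Big),\quad\dots.
\]

The proof follows the method of Gelfond and Schneider, applied to elliptic
functions of the second kind with algebraic multipliers. Such functions have
long been used in connection with periods of the third kind~\cite{Laur,Wald}.
The point here is that translation by a period multiplies them by an
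\emph{algebraic} number. Hence the degree of their values in the transcendental
quantities does not grow with the number of interpolation points. Complex
multiplication then doubles the number of available functions, as it does
in~\cite{Phil1,Wust1}.

The examples are verified in Section~\ref{S2}. Section~\ref{S3} reduces
Theorem~\ref{T1} to an inequality valid for every algebraic $\tau$.
Sections~\ref{S4} through~\ref{S6} supply the analytic, arithmetic and
combinatorial tools, and Section~\ref{S7} proves the inequality.

\section{Definitions and Additional Examples}
\label{S2}

Put $\Lambda:=\Z+\Z\tau$ and $\Omega:=2\pi i\Lambda$. A Weierstrass function
with algebraic invariants has a period lattice $\omega\Lambda$, and it is
related to ours by a change of scale. Theorem~\ref{T1} therefore has the
following equivalent form.

\begin{Cor}
\label{C1}
Let $\wp^*$ be a Weierstrass function with algebraic invariants and complex
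multiplication, and let $\omega$ be a primitive period. If
$\alpha_1,\dots,\alpha_k$ are multiplicatively independent algebraic numbers,
then $\omega/\pi$ and the $k$ numbers $\wp^*(\omega\log\alpha_j/2\pi i)$ are
algebraically independent.
\end{Cor}

\begin{proof}
We have $\wp^*(\omega u/2\pi i)=(2\pi i/\omega)^2\wp(u)$. Also, $g$ is a nonzero
algebraic multiple of $(\omega/\pi)^4$ or $(\omega/\pi)^6$.
\end{proof}

In the three examples below, $\tau=i$. Thus $\Omega=2\pi\Z[i]$. With
$e_1:=\wp(\pi)$ we have $\wp(\pi i)=-e_1$, $\wp(\pi+\pi i)=0$ and $g_2=4e_1^2$.

\begin{example}
The function $\sl^{-2}$ is the Weierstrass function of $\varpi\Z[i]$, with
invariants $4$ and $0$. Corollary~\ref{C1} with $\omega=i\varpi$ and
$\alpha_j=p_j^2$ gives the second example of Section~\ref{S1}.
\end{example}

\begin{example}
Let $s(\alpha):=\sum_{n\in\Z}(\alpha e^{\pi n}+\alpha^{-1}e^{-\pi n})^{-1}$.
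Then $s(e^u)^2$ is elliptic for $\pi\Z[i]$, has a double pole at $u=\pi i/2$,
and vanishes at $u=(\pi+\pi i)/2$. Comparing principal parts gives
\[
   s(\alpha)^2=e_1-\wp(\log(-\alpha^2)),\qquad s(1)^2=2e_1.
\]
So $s(1),s(\alpha_1),\dots,s(\alpha_k)$ are algebraically independent whenever
the $\alpha_j$ are multiplicatively independent algebraic numbers.
\end{example}

\begin{example}
Let $\vartheta(\alpha):=\sum_{n\in\Z}e^{-\pi n^2}\alpha^n$. Comparing divisors
and values at $\alpha=1$ gives
\[
   \bigg(\frac{\vartheta(-\alpha)}{\vartheta(\alpha)}\bigg)^2
   =\frac1{\sqrt2}\bigg(1-\frac{e_1}{\wp(\log\alpha)}\bigg).
\]
Hence the quotients $\vartheta(-p)/\vartheta(p)$, for $p$ prime, are
algebraically independent.
\end{example}

\section{Reductions}
\label{S3}

For an $\R$-linear map $\ell:\C\to\C$, define
\[
   u(\ell):=\tau\ell(1)-\ell(\tau),\qquad \|\ell\|:=|\ell(1)|+|\ell(\tau)|.
\]
We call $\ell$ \emph{algebraic} if the character $\lambda\mapsto
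e^{\ell(\lambda)}$ of $\Lambda$ takes algebraic values. We call several such
maps \emph{independent} if their characters are multiplicatively independent.

\begin{theorem}
\label{T2}
Let $\tau$ be algebraic, and let $\ell_1,\dots,\ell_\nu$ be algebraic and
independent. Let $t$ be the transcendence degree of the field generated over
$\Q$ by $g_2$, $g_3$ and those of the values $\wp(u(\ell_j))$ which are finite.
Then
\[
   t\ge1+\nu/2.
\]
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{T1}]
To each $\alpha_j$ attach the two maps whose values at $(1,\tau)$ are
$(0,-\log\alpha_j)$ and $(\log\alpha_j,0)$. These $\nu=2k$ maps are algebraic
and independent. The corresponding points $u(\ell)$ are $\log\alpha_j$ and
$\tau\log\alpha_j$, and Theorem~\ref{T2} gives $t\ge k+1$.

On the other hand, the $j$-invariant is algebraic, so $g_2$ and $g_3$ are
algebraic over $\Q(g)$. By complex multiplication, a finite value $\wp(\tau u)$
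is algebraic over $\Q(g,\wp(u))$, and over $\Q(g)$ if $u\in\Omega$. The field in
Theorem~\ref{T2} is therefore algebraic over the field generated by $g$ and the
finite values among the $\wp(\log\alpha_j)$. Since $t\ge k+1$, all $k$ values
are finite, and the $k+1$ generators are algebraically independent.
\end{proof}

Theorem~\ref{T2} will in turn be reduced to a construction of polynomials, by
the following special case of Philippon's criterion
\cite[Th\'eor\`eme~2.11]{Phil2}. The \emph{length} of a polynomial is the sum of
the absolute values of its coefficients.

\begin{theorem}[Philippon]
\label{T3}
Let the coordinates of $\xi\in\C^n$ generate a field of transcendence degree
$t$. Let $D_h\le H_h$ and $U_h\le R_h$ be four increasing unbounded sequences.
Suppose that $U_h/((H_h+D_h)D_h^t)$ is increasing for large $h$, and that
\[
   \frac{U_h^{t+2}}{H_{h+1}D_{h+1}^tR_{h+1}^{t+1}}\longrightarrow\infty.
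\]
Let $\mathcal F_h$ be the set of $P\in\Z[X_1,\dots,X_n]$ of degree at most $D_h$
and length at most $e^{H_h}$ for which $|P(\xi)|\le e^{-U_h}$. Then, for
infinitely many $h$, the members of $\mathcal F_h$ have a common zero within
distance $e^{-R_h}$ of $\xi$.
\end{theorem}

From here through Section~\ref{S7} we keep the hypotheses of Theorem~\ref{T2}.
We write $K_0$ for the algebraic closure in $\C$ of the field described there.

\section{Sigma Function Representations}
\label{S4}

\subsection{Functions of the Second Kind}

Let $\sigma$ be the sigma function of $\Omega$. There is an $\R$-linear map
$\eta:\C\to\C$ such that
\begin{equation}
   \sigma(u+2\pi i\lambda)=\pm\sigma(u)e^{\eta(\lambda)(u+\pi i\lambda)},
   \qquad\lambda\in\Lambda,
   \label{quasi}
\end{equation}
and Legendre's relation reads $\tau\eta(1)-\eta(\tau)=1$. Given $\ell$, put
$c(\ell):=\eta(1)u(\ell)-\ell(1)$. Evaluating at $z=1$ and $z=\tau$ shows that
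\begin{equation}
   \ell(z)=\eta(z)u(\ell)-c(\ell)z,\qquad z\in\C.
   \label{ellz}
\end{equation}
We shall work with
\[
   \Phi_\ell(z):=\sigma(u(\ell)+2\pi iz)\,e^{-c(\ell)z},
\]
which is entire in $z$, $\ell(1)$ and $\ell(\tau)$. By~(\ref{quasi}),
\begin{equation}
   \log|\Phi_\ell(z)|\le C_0(|z|^2+\|\ell\|^2+1),
   \label{growth}
\end{equation}
where $C_0$ depends only on $\tau$.

Let $M\ge2$ be an integer, and let $\mu$ range over the $M^2$ points
$(n_1+n_2\tau)/M$ with $0\le n_1,n_2<M$. Define the vector $X(u)=(X_\mu(u))_\mu$
by
\[
   X_\mu(u):=\gamma_\mu\,\sigma(u+2\pi i\mu)\,e^{-\eta(\mu)u},
\]
where the nonzero constants $\gamma_\mu$ will be chosen in a moment. If
$z=\mu+\lambda$ with $\lambda\in\Lambda$, then~(\ref{quasi}) and~(\ref{ellz})
give
\begin{equation}
   \Phi_\ell(z)=\kappa(z)\,e^{\ell(z)}X_\mu(u(\ell)),\qquad
   \kappa(z):=\pm\gamma_\mu^{-1}e^{2\pi i\eta(\lambda)(\mu+\lambda/2)}.
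   \label{values}
\end{equation}
The factor $\kappa(z)$ does not depend on $\ell$. After enlarging $C_0$, still
in terms of $\tau$ alone, we have
\begin{equation}
   \big|\log|\kappa(z)|\big|\le C_0|z|^2+O(1).
   \label{kappa}
\end{equation}
We now fix $M\ge2$ so large that
\begin{equation}
   3M^2\log2\ge(26C_0+2)\,\Im\tau.
   \label{Mdef}
\end{equation}

\subsection{The Elliptic Normal Curve}

The $X_\mu$ have no common zero. So~(\ref{quasi}) and compactness give, in the
maximum norm,
\begin{equation}
   \log\|X(u)\|\ge-O(|u|^2+1).
   \label{Xlow}
\end{equation}
Replacing $u$ by $u+2\pi i\lambda$ multiplies $X_\mu/X_0$ by
$\exp(2\pi i(\eta(\lambda)\mu-\eta(\mu)\lambda))$. By Legendre's relation, these
multipliers are the $M^2$ distinct characters of $\Lambda/M\Lambda$. The
quotients $X_\mu/X_0$ are therefore linearly independent functions on the curve
$E:=\C/M\Omega$. They have at most simple poles, at the $M^2$ points of
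$\Omega/M\Omega$. By the Riemann--Roch theorem they form a basis of the
corresponding complete linear system. Thus $X$ embeds $E$ as a projectively
normal curve of degree $M^2$.

The Weierstrass function of $E$ is $M^{-2}\wp(u/M)$. Hence $E$, the derivation
$d/du$, the torsion points of $E$, and the points $u(\ell_j)\in E$ are all
defined over $K_0$. Since the divisor of $X_\mu/X_0$ consists of torsion points,
we can choose the $\gamma_\mu$ so that the embedding is defined over $K_0$.

\section{Multiplication Formulae}
\label{S5}

We need coordinates for the points $\sum_js_ju(\ell_j)$, $0\le s_j<S$, of degree
not much more than $S^2$. We obtain them by expanding the $s_j$ in a large base.
Fix an integer $b\ge2$, and call $\sum_jd_ju(\ell_j)$ a \emph{digit} if
$0\le d_j<b$ for all $j$.

\begin{lemma}
\label{L1}
For each digit $d$ there is a finite family of $M^2$-tuples of forms of degree
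$b^2+1$, with coefficients in $K_0$, having the following property. For every
$u$, the value of each tuple at $X(u)$ is a multiple of $X(bu+d)$, and at least
one of these values is nonzero.
\end{lemma}

\begin{proof}
Let $\psi(u):=bu+d$. The line bundle $\mathcal O(b^2+1)\otimes\psi^*\mathcal
O(-1)$ on $E$ has degree $M^2\ge2$, so it is generated by its global sections.
For each $f$ in a $K_0$-basis of these sections, the products $f\cdot\psi^*X_\mu$
are sections of $\mathcal O(b^2+1)$. By projective normality, they are
restrictions of forms.
\end{proof}

\subsection{The Coefficient Ring}

Fix $\mu_0$ with $X_{\mu_0}(0)\ne0$, and put $Y:=X/X_{\mu_0}$. The ring generated
by the $Y_\mu$ over $K_0$ is the coordinate ring of an affine part of $E$, so it
is stable under $d/du$. Thus each $Y_\mu'$ is a fixed polynomial in $Y$.

Let $F$ be a number field containing $\tau$, $\bar\tau$, and all
$e^{\ell_j(1)/M}$ and $e^{\ell_j(\tau)/M}$. Let $K\subset K_0$ be a finitely
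generated field of transcendence degree $t$ which contains $F$, the coordinates
of $Y(0)$, the coefficients of the polynomials just mentioned, and the
coefficients in Lemma~\ref{L1}. Write $K=F(\theta,y)$, where
$\theta=(\theta_1,\dots,\theta_t)$ is a transcendence basis and the monic minimal
polynomial of $y$ over $F(\theta)$ has coefficients in $\mathcal O_F[\theta]$.
Then
\[
   A:=\mathcal O_F[\theta,y]
\]
is a free $\Z[\theta]$-module. Fix a basis $a_1,\dots,a_p$. Every element of $K$
has a denominator in $\Z[\theta]$ with respect to $A$, so we may assume that the
forms in Lemma~\ref{L1} have coefficients in $A$.

Each $x\in A$ is represented by a unique integer polynomial in
$\xi:=(\theta,a_1,\dots,a_p)$ which is a linear form in the $a_j$. We say that
$x$ has \emph{type} $(D,H)$ if this polynomial has degree $O(D)$ and length
$e^{O(H)}$. Under multiplication, degrees and logarithms of lengths are
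subadditive up to an additive constant.

Repeated differentiation expresses $Y^{(n)}(0)$ by integer polynomials in fixed
elements of $K$, of degree $O(n+1)$ and length $(n+2)^{O(n+1)}$. Consequently,
there is a nonzero $\beta\in\Z[\theta]$ such that the vector
\[
   Z(\eps):=\beta\,Y(\beta(\tau-\bar\tau)\eps)
\]
satisfies
\begin{equation}
   Z^{(n)}(0)\text{ has coordinates in $A$ of type }(n+1,(n+1)\log(n+2)).
   \label{Ztype}
\end{equation}
Fix a closed disc $|\eps|\le\eps_0$ on which $Z$ is holomorphic.

\subsection{The Functions and Their Values}

Let $h$ be a large integer. Implied constants never depend on $h$. Put
\[
   S:=b^h,\qquad\delta:=(b^2+1)^h,\qquad
   \mathcal E:=\Big\{\sum_{j=1}^\nu s_j\ell_j:\ s_j\in\Z,\ 0\le s_j<S\Big\},
\]
so that $S^2\le\delta\le S^3$. We deform each $\ell\in\mathcal E$ to
\[
   \ell_\eps(z):=\ell(z)+S\beta\eps\bar z,\qquad\text{so that}\quad
   u(\ell_\eps)=u(\ell)+S\beta(\tau-\bar\tau)\eps.
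\]
This deformation is what produces the term $1$ in Theorem~\ref{T2}.

\begin{lemma}
\label{L2}
For each $\ell\in\mathcal E$ there is a function $w_\ell$, holomorphic on
$|\eps|\le\eps_0$, such that $W_\ell(\eps):=w_\ell(\eps)X(u(\ell_\eps))$ has the
following properties.
\begin{itemize}
\item[(a)] $\log|w_\ell(\eps)|\le O(\delta)$ on the disc.
\item[(b)] $\log\|W_\ell(0)\|\ge-O(\delta)$.
\item[(c)] For $n<S^2$, the coordinates $W_{\ell,\mu}^{(n)}(0)$ lie in $A$ and
have type $(\delta,\delta\log\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write the $s_j$ in base $b$. By Horner's rule, $h$ steps of the form
$u\mapsto bu+d$ lead from $\beta(\tau-\bar\tau)\eps$ to $u(\ell_\eps)$. Start
with the vector $Z(\eps)$. At each step, apply that tuple of Lemma~\ref{L1} whose
value at $\eps=0$ has the largest norm. The result $W_\ell(\eps)$ is a multiple
of $X(u(\ell_\eps))$, and the factor $w_\ell$ is holomorphic because $X$ never
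vanishes.

By compactness of $E$, a step replaces a vector of norm $v$ at $\eps=0$ by one of
norm at least a constant times $v^{b^2+1}$. This gives (b).

The same recursion shows that $W_\ell=\mathbf P(Z)$, where $\mathbf P$ is a tuple
of forms of degree $\delta$ whose coefficients have type $(\delta,\delta)$. Hence
$\log\|W_\ell(\eps)\|\le O(\delta)$ on the disc. Since
$|u(\ell_\eps)|^2=O(S^2)$, (a) follows from~(\ref{Xlow}).

Finally, the $n$th derivative of a monomial of degree $\delta$ in $Z$ is a sum of
$\delta^n$ products of $\delta$ derivatives whose orders add up to $n$. As
$n<\delta$, (c) follows from~(\ref{Ztype}).
\end{proof}

For $\ell\in\mathcal E$ and $0\le n<S^2$, define the entire function
\[
   \Phi_{\ell,n}(z):=\frac{\partial^n}{\partial\eps^n}
   \big(w_\ell(\eps)\Phi_{\ell_\eps}(z)\big)\Big|_{\eps=0}.
\]
By~(\ref{growth}), Lemma~\ref{L2}(a) and Cauchy's inequality,
\begin{equation}
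   \log|\Phi_{\ell,n}(z)|\le C_0|z|^2+O(\delta\log\delta).
   \label{Phin}
\end{equation}
For $z\in\mu+\Lambda$, equation~(\ref{values}) gives
$\Phi_{\ell,n}(z)=\kappa(z)G_{\ell,n}(z)$, where
\begin{equation}
   G_{\ell,n}(z):=e^{\ell(z)}\sum_{j=0}^n\binom nj(S\beta\bar z)^j\,
   W_{\ell,\mu}^{(n-j)}(0).
   \label{Gdef}
\end{equation}
On each coset, $z$ enters~(\ref{Gdef}) only through algebraic numbers.

\section{Exponential Polynomials}
\label{S6}

Our zero estimate is a difference analogue of the determinant argument of Siegel
and Shidlovskii. Let $B_m:=\{n_1+n_2\tau:0\le n_1,n_2<m\}\subset\Lambda$.

\begin{lemma}
\label{L3}
Let $\chi_1,\dots,\chi_r$ be distinct characters of $\Lambda$. Let
$Q_1,\dots,Q_r\in\C[z,w]$, not all zero, have degree less than $T$ in $z$ and
less than $m/r$ in $w$, where $m/r$ is a positive integer. Let $\mu\in\C$, and
put
\[
   f(\lambda):=\sum_{j=1}^r\chi_j(\lambda)\,
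   Q_j(\mu+\lambda,\bar\mu+\bar\lambda).
\]
Then there are fewer than $mT$ points $\lambda_0\in\Lambda$ for which $f$
vanishes on all of $\lambda_0+B_m$.
\end{lemma}

\begin{proof}
Discard the zero polynomials, and let $n_j:=\deg_wQ_j$. Let $\mathcal V$ be the
$\C(z)$-vector space of tuples $(P_j)$ with $P_j\in\C(z)[w]$ and $\deg_wP_j\le
n_j$. Its dimension $v$ is at most $m$. The lattice acts semilinearly on
$\mathcal V$ by
\[
   \mathcal T_\lambda(P_j):=
   \big(\chi_j(\lambda)P_j(z+\lambda,w+\bar\lambda)\big).
\]
Let $Q:=(Q_j)$, and let $\mathcal V_s$ be the span of the $\mathcal
T_{k_1+k_2\tau}Q$ with $k_1,k_2\ge0$ and $k_1+k_2<s$. If $\mathcal
V_{s+1}=\mathcal V_s$, then $\mathcal V_s$ is stable under $\mathcal T_1$ and
$\mathcal T_\tau$. Therefore $\mathcal V_v$ contains all translates with
$k_1,k_2\ge0$.

We claim that $\mathcal V_v=\mathcal V$. Otherwise, there are $y_{j,n}\in\C[z]$,
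not all zero, such that
\[
   \sum_j\chi_j(\lambda)\sum_{n=0}^{n_j}y_{j,n}(z)\,
   (\partial_w^nQ_j)(z+\lambda,\bar\lambda)=0
\]
for all $\lambda=k_1+k_2\tau$ with $k_1,k_2\ge0$. Fix $z$ with some
$y_{j,n}(z)\ne0$. The left side is an exponential polynomial in $(k_1,k_2)$, and
the $\chi_j$ are distinct. So each inner sum vanishes as a polynomial in
$(k_1,k_2)$, or equivalently in the independent variables $\lambda,\bar\lambda$.
But for fixed $j$ the polynomials $\partial_w^nQ_j$ have distinct degrees in $w$.
Hence all $y_{j,n}(z)$ vanish, a contradiction.

We can thus choose $v$ translates $\mathcal T_\lambda Q$, $\lambda\in B_m$, which
form a basis of $\mathcal V$. Their coefficients with respect to the powers of
$w$ form a square matrix, whose determinant $\Delta(z)$ is a nonzero polynomial
of degree less than $mT$. Suppose that $f$ vanishes on $\lambda_0+B_m$, and let
$z_0:=\mu+\lambda_0$. At $z=z_0$ the matrix annihilates the nonzero vector
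$(\chi_j(\lambda_0)\bar z_0^{\,n})_{j,n}$. Therefore $\Delta(z_0)=0$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}
\label{S7}

Suppose that $2t<\nu+2$. Choose the base $b$ of Section~\ref{S5} so large that
\begin{equation}
   b^{\nu+2}>(b^2+1)^t.
   \label{bdef}
\end{equation}
The number of functions $\Phi_{\ell,n}$ is $m:=S^{\nu+2}$. Put
\[
   N:=m^2,\qquad T:=c_1m^3,\qquad H:=m^3\log m,\qquad R:=N^2(\log N)^2,
\]
where $c_1$ is a positive integer to be chosen below. Note that $mT=c_1N^2$ and
$H=o(N^2)$. Each of $\delta\log\delta$, $SN$ and $T\log N$ is $O(H)$. Given
$c_1$, choose $c_2$ so that, for large $N$, every coset $\mu+\Lambda$ has at
least $c_1N^2$ points of modulus at most $(c_2-1)N$.

\subsection{The Auxiliary Function}

Let $z\in M^{-1}\Lambda$ with $|z|\le c_2N$, and let $\ell\in\mathcal E$. The
number $e^{\ell(z)}$ is a product of powers of fixed elements of $F$, with
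exponents $O(SN)$. So there is a positive integer $J=e^{O(H)}$ such that all the
numbers
\[
   Jz^r\bar z^je^{\ell(z)},\qquad 0\le r<T,\quad0\le j<S^2,
\]
lie in $\mathcal O_F$ and have conjugates of size $e^{O(H)}$. By~(\ref{Gdef}) and
Lemma~\ref{L2}(c), $Jz^rG_{\ell,n}(z)$ is an element of $A$ of type $(\delta,H)$.
The constant in the bound for its degree does not depend on $c_1$ or $c_2$.

We seek $c_{\ell,n,r}\in\Z[\theta]$, of degree at most $\delta$ in each
$\theta_j$ and not all zero, such that
\begin{equation}
   \sum_{\ell\in\mathcal E}\sum_{n<S^2}\sum_{r<T}
   c_{\ell,n,r}\,Jz^rG_{\ell,n}(z)=0
   \qquad(z\in M^{-1}\Lambda,\ |z|\le N).
   \label{siegel}
\end{equation}
Expanded in the basis of $A$, this is a system of $O(N^2\delta^t)$ linear
equations over $\Z$ in at least $c_1N^2\delta^t$ unknowns. Fix $c_1$ so that
there are at least twice as many unknowns as equations. Siegel's lemma then gives
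a solution in which every $c_{\ell,n,r}$ has type $(\delta,H)$.

\subsection{Specialization}

We shall apply Theorem~\ref{T3} to $\xi=(\theta,a_1,\dots,a_p)$, with
\[
   D_h:=C\delta,\qquad H_h:=CH,\qquad U_h:=N^2,\qquad R_h:=R,
\]
where $C$ is a sufficiently large constant. The quotient required to tend to
infinity has the order of magnitude
\[
   \frac{m}{\delta^th^{2t+3}}
   =\frac1{h^{2t+3}}\bigg(\frac{b^{\nu+2}}{(b^2+1)^t}\bigg)^h.
\]
So that hypothesis holds by~(\ref{bdef}), as does the monotonicity hypothesis.
Hence, for some arbitrarily large $h$, the set $\mathcal F_h$ has a common zero
$\tilde\xi$ within $e^{-R}$ of $\xi$. We shall find a member of $\mathcal F_h$
which does not vanish there.

The set $\mathcal F_h$ contains the finitely many polynomials which express $1$
and the products $a_ia_j$ in the basis $a_1,\dots,a_p$. Therefore
$\xi\mapsto\tilde\xi$ defines a ring homomorphism $\varphi:A\to\C$, and
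\begin{equation}
   |\varphi(x)-x|\le e^{-R+O(H)}\qquad\text{for $x$ of type }(\delta,H).
   \label{close}
\end{equation}
For large $h$ it follows that $\varphi$ is the identity on $\mathcal O_F$, that
$\varphi(\beta)\ne0$, and, by Lemma~\ref{L2}(b), that
\begin{equation}
   \varphi(W_\ell(0))\ne0\qquad\text{for every }\ell\in\mathcal E.
   \label{Wnonzero}
\end{equation}

It may happen that $\varphi$ kills all the $c_{\ell,n,r}$. We avoid this by
differentiating them, a device familiar from~\cite{Chud,Diaz,Phil2}. The
derivations $\partial/\partial\theta_j$ extend to $K$, and they preserve
$A[1/\beta']$ for some fixed nonzero $\beta'\in\Z[\theta]$. For large $h$, the
map $\varphi$ extends to this ring. Let $\partial$ be a monomial in these
derivations, of least possible order, such that some
$\varphi(\partial c_{\ell,n,r})$ is nonzero. The polynomials
$c^*_{\ell,n,r}:=\partial c_{\ell,n,r}$ again have type $(\delta,H)$. Put
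\[
   V(z):=\sum_{\ell,n,r}c^*_{\ell,n,r}\,Jz^rG_{\ell,n}(z),\qquad
   \Psi(z):=\sum_{\ell,n,r}c^*_{\ell,n,r}\,Jz^r\Phi_{\ell,n}(z).
\]
Then $\Psi$ is entire, and $\Psi=\kappa V$ on $M^{-1}\Lambda$. At lattice points
with $|z|\le c_2N$, the value $V(z)$ is an element of $A$ of type $(\delta,H)$.
Apply $\partial$ and then $\varphi$ to~(\ref{siegel}). By Leibniz's rule and the
minimality of $\partial$,
\begin{equation}
   \varphi(V(z))=0\qquad(z\in M^{-1}\Lambda,\ |z|\le N).
   \label{vanish}
\end{equation}

Next, choose $\ell$ for which some $\varphi(c^*_{\ell,n,r})$ is nonzero.
By~(\ref{Wnonzero}), we can choose $\mu$ with $\varphi(W_{\ell,\mu}(0))\ne0$.
By~(\ref{Gdef}), the values $\varphi(V(\mu+\lambda))$ are given by a sum of the
form considered in Lemma~\ref{L3}, with the $S^\nu$ distinct characters attached
to $\mathcal E$. The polynomial belonging to the chosen $\ell$ is nonzero.
Indeed, $\varphi$ turns the sum in~(\ref{Gdef}) into a polynomial in $\bar z$ of
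degree exactly $n$, so terms with different $n$ cannot cancel. The points of
$B_m$ have modulus at most $N$. Lemma~\ref{L3} and the choice of $c_2$ now show
that $\varphi(V(z))\ne0$ for some $z\in M^{-1}\Lambda$ with $|z|\le c_2N$.

Let $z_0$ be such a point of least modulus $\rho$. By~(\ref{vanish}),
$N<\rho\le c_2N$.

\subsection{Interpolation}

Let $\mathcal N$ be the set of points of $M^{-1}\Lambda$ of modulus less than
$\rho$. For large $h$ we have
\[
   3M^2\rho^2/\Im\tau\le|\mathcal N|=O(N^2).
\]
If $w\in\mathcal N$, then $\varphi(V(w))=0$. Hence $|\Psi(w)|\le e^{-R+O(N^2)}$,
by~(\ref{close}) and~(\ref{kappa}). Hermite's interpolation formula reads
\[
   \Psi(z_0)=\frac1{2\pi i}\oint_{|z|=5\rho}\frac{\Psi(z)}{z-z_0}
   \prod_{w\in\mathcal N}\frac{z_0-w}{z-w}\,dz
   +\sum_{w\in\mathcal N}\Psi(w)
   \prod_{\substack{w'\in\mathcal N\\w'\ne w}}\frac{z_0-w'}{w-w'}.
\]
Each quotient in the last product is $O(N)$, so the sum is at most
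$e^{-R+O(N^2\log N)}$. In the integral, each quotient in the product has modulus
at most $\frac12$, and $\log|\Psi(z)|\le25C_0\rho^2+O(H)$ by~(\ref{Phin}).
Dividing by $\kappa(z_0)$ and using~(\ref{kappa}) and~(\ref{Mdef}), we obtain
\[
\begin{split}
   |V(z_0)|&\le\exp\big(26C_0\rho^2-|\mathcal N|\log2+O(H)\big)
      +\exp\big(-R+O(N^2\log N)\big)\\
   &\le e^{-2\rho^2+O(H)}+e^{-R/2}\le e^{-N^2}
\end{split}
\]
for large $h$. The polynomial representing $V(z_0)$ therefore belongs to
$\mathcal F_h$. Its value at $\tilde\xi$ is $\varphi(V(z_0))\ne0$. This
contradiction completes the proof of Theorem~\ref{T2}, and with it that of
Theorem~\ref{T1}.\qed

\begin{remark}
Theorem~\ref{T2} is best possible, since equality holds for the maps used in the
deduction of Theorem~\ref{T1}.
\end{remark}

\section{Open Conjectures}

If $\tau$ is algebraic but not quadratic, the same choice of maps shows that at
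least $k+1$ of the $2k+2$ numbers $g_2$, $g_3$, $\wp(\log\alpha_j)$,
$\wp(\tau\log\alpha_j)$ are algebraically independent. One expects all of them to
be so, and we have not proved this. In the quadratic case, the full list
(\ref{conj}) is out of reach of our method. Derivatives of $\Phi_\ell$ with
respect to $z$ would bring in $\pi$, $\log\alpha_j$ and $\zeta(\log\alpha_j)$,
but they do not supply enough new functions to separate these numbers.

\end{document}
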